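# Asymptotically Optimal Roundtrip Routing in Directed Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

A compact roundtrip routing scheme delivers a message and its reply in a directed graph, using small routing tables. With $\widetilde O(n^{1/k})$ words at every vertex, the Erdős girth conjecture forces roundtrip stretch at least $2k-1$. Roditty, Thorup, and Zwick [SODA'02] achieved $4k+\varepsilon$, and the best bound to date is the recent $4k-5$ of Chechik and Lifshitz. The leading coefficient has remained open.

We show that the coefficient $2$ is attainable. Our main result is a labeled scheme with roundtrip stretch $2k+O(k/\sqrt{\log k})$ and $\widetilde O(n^{1/k})$ words at every vertex. A simpler scheme has roundtrip stretch $\frac83k$, which improves on $4k-5$ for every $k\ge4$. Both schemes work for arbitrary positive weights, route deterministically, need no handshake, and have labels and headers of polylogarithmic size.

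## 1 Introduction

In many networks, a link can be used in only one direction, or has different costs in its two directions. We study routing in such networks, modeled as strongly connected directed graphs with $n$ vertices and positive edge weights.

A *labeled routing scheme* first examines the whole graph, and gives each vertex $v$ a table $\mathtt{RT}(v)$ and a label $\mathtt L(v)$. Afterwards, a source that holds $\mathtt L(v)$ can send a message to $v$. Each vertex on the way chooses an outgoing edge from its own table, the label $\mathtt L(v)$, and a rewritable header. We write $d(u,v)$ for the distance from $u$ to $v$, and $\hat d(u,v)$ for the length of the route.

Small tables cannot approximate one-way distances in directed graphs. Cowen and Wagner [CW04] therefore introduced the *roundtrip distance* $\rho(u,v)=d(u,v)+d(v,u)$. A scheme has *roundtrip stretch* $\alpha$ if
$$\hat d(u,v)+\hat d(v,u)\le\alpha\,\rho(u,v)\qquad\text{for all }u,v.$$

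Cowen and Wagner obtained roundtrip stretch $2^k-1$ with tables of average size $\widetilde O(n^{1/k})$. Roditty, Thorup, and Zwick [RTZ08] reduced the stretch to $4k+\varepsilon$ and bounded every table, with a logarithmic dependence on the weights. They also obtained stretch $3$ for $k=2$, and Kadria and Roditty [KR25] obtained $7$ for $k=3$. Most recently, Chechik and Lifshitz [CL26] obtained $4k-5$ for every $k\ge2$, with no dependence on the weights.

For this storage, the girth conjecture of Erdős [Erd64] gives a lower bound of $2k-1$ (see [TZ01, KR25]). Kadria and Roditty matched it in undirected graphs and in directed graphs of small hop diameter. They singled out the gap in general directed graphs as the main open problem on roundtrip routing [KR25, Problem 3]. In this paper, we close this gap up to a lower-order term.

**Our techniques.** We color the destinations so that a message only has to reach *some* vertex of the color of its destination. The number of colors near a vertex grows slowly with the distance. Where the graph grows faster than the colors do, a small region can afford a private path to every nearby color. Where it does not, a sparse cover of small radius exists. Section 3 describes these ideas in more detail.

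### 1.1 The optimal leading coefficient

Our main result lowers the leading coefficient from $4$ to $2$, which is optimal under the girth conjecture.

**Theorem 1.** *Let $k\ge2$ be an integer. Every strongly connected directed graph with positive weights has a labeled routing scheme with roundtrip stretch $2k+O(k/\sqrt{\log k})$, in which every table has $\widetilde O(n^{1/k})$ words, and labels and headers have $\widetilde O(k)$ words.*

The routing is deterministic, and the reply uses no information gathered by the first message. All hidden constants are absolute.

### 1.2 An explicit bound for every $k$

The lower-order term in Theorem 1 is negligible only for very large $k$. Our second result improves the best known bound for every $k\ge4$.

**Theorem 2.** *Let $k\ge2$ be an integer. Every strongly connected directed graph with positive weights has a labeled routing scheme with roundtrip stretch $\frac83k$, in which every table has $\widetilde O(n^{1/k})$ words, and labels and headers have $\widetilde O(k)$ words.*

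| Roundtrip stretch | Table size | Reference |
|---|---|---|
| $2^k-1$ | $\widetilde O(n^{1/k})$ on average | [CW04] |
| $4k+\varepsilon$ | $\widetilde O(\varepsilon^{-1}n^{1/k}\log (n\Delta))$ | [RTZ08] |
| $7$ | $\widetilde O(n^{1/3})$ | [KR25] |
| $2k-1$ | $\widetilde O(D_{\rm hop}\,n^{1/k})$ | [KR25] |
| $4k-5$ | $\widetilde O(n^{1/k})$ | [CL26] |
| $\frac83k$ | $\widetilde O(n^{1/k})$ | Theorem 2 |
| $2k+O(k/\sqrt{\log k})$ | $\widetilde O(n^{1/k})$ | Theorem 1 |

*Table 1: Roundtrip routing in directed graphs. Here $\Delta$ is the ratio of the largest weight to the smallest, and $D_{\rm hop}$ is the hop diameter, which can be $n-1$.*

### 1.3 Related work

Stretch $2k-1$ is known for roundtrip spanners [CDG20] and for directed tree covers [CL26]. These results do not yield routing schemes with the same stretch, since the source must identify a good tree from a short label. In undirected graphs, the one-way stretch $4k-5$ of Thorup and Zwick [TZ01] was improved in several models by balancing a detour through an extra pivot against a fallback route [Che13, KR25, CKLR26]. The proof of Theorem 2 uses a balance of this kind.

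### 1.4 Organization

Section 2 sets up our tools, and Section 3 outlines the proofs. Section 4 presents the routing framework and proves Theorem 2. Section 5 derives Theorem 1 from a lemma on routing to a color, which Section 6 proves. Section 7 lists open problems, and Appendix A proves two sampling bounds.

## 2 Preliminaries

Let $G=(V,E)$ be the input graph, with $n\ge2$. The port numbers of the outgoing edges are part of the input. For $X\subseteq V$, let $d_X$ denote distances in $G[X]$. A word holds $O(\log n)$ bits or the length of one walk, and $\widetilde O(\cdot)$ suppresses a fixed power of $\log n$. We assume that $k=O(\log n)$, since a larger $k$ does not reduce the storage bound.

### 2.1 Trees and itineraries

We use the following tree routing scheme.

**Lemma 1** ([TZ01, FG01]). *The vertices of a tree $T$ with at most $n$ vertices and given $O(\log n)$-bit port numbers can be assigned labels $\mathtt L(x,T)$ of $O(\log^2n)$ bits, so that $\mathtt L(x,T)$ and $\mathtt L(y,T)$ determine the port at $x$ of the path from $x$ to $y$ in $T$.*

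Our routes are composed of two kinds of *legs*.

- An *in-forest* $F$ is an acyclic set of edges, with at most one edge leaving each vertex. The tail of each edge stores the identifier of $F$ and the port of the edge. An *up-leg* follows $F$ from the current vertex, until it reaches a vertex that has no outgoing edge in $F$.
- An *out-tree* $T$ is a tree directed away from its root. Each of its vertices $x$ stores the identifier of $T$ and $\mathtt L(x,T)$. A *down-leg* goes from the root to a vertex of $T$, using Lemma 1.

An *itinerary* is a sequence of legs, each starting where the previous one ends. A leg is described by $\widetilde O(1)$ words, so a message can follow an itinerary of $O(k)$ legs with a header of $\widetilde O(k)$ words. The *load* of a family of in-forests and out-trees is the largest number of them for which a single vertex stores information.

For $c\in X\subseteq V$, the *double tree* $T(c,X)$ [RTZ08] consists of a shortest-path in-tree to $c$ and a shortest-path out-tree from $c$ in $G[X]$. They span the vertices that can reach $c$, and that can be reached from $c$, respectively, in $G[X]$.

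### 2.2 Ranks

A *hierarchy of depth $q$* on a set $S$ is a sequence $S=A_0\supseteq A_1\supseteq\cdots$ with $A_i=\emptyset$ for $i\ge q$. The *rank* $r(c)$ of $c\in S$ is the largest $i$ with $c\in A_i$. A *list* is a sequence of distinct elements of $S$. The next lemma is the sampling argument of Thorup and Zwick [TZ05]. We prove it in Appendix A.

**Lemma 2.** *Let $\mu\ge1$, and let $q=O(\log n)$ be a positive integer. Given at most $n^3$ lists, each of length at most $\mu^q$, there is a hierarchy of depth $q$ with the following property, where $\lambda=O(\log n)$. For every list and all integers $i\ge0$ and $j\ge1$, at most $\lambda\mu^j$ elements of $A_i$ precede the first element of $A_{i+j}$ in the list. If the list has no element of $A_{i+j}$, all its elements of $A_i$ are counted.*

We always apply the lemma with $q=O(k)$. We fix one $\lambda\ge8$ that works for all the applications, and set
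$$m=k\lambda n^{1/k}=\widetilde O(n^{1/k}).$$

## 3 Overview

**The framework.** Fix a scale $R$ slightly above $\rho(u,v)$, and measure lengths in units of $R$. Call two vertices neighbors if they lie on a common closed walk of length at most $R$. In the resulting undirected graph, we build the clusters of Thorup and Zwick [TZ05], and give every vertex $v$ two pivots.

The *far pivot*, at distance $t'(v)$, has all the neighbors of $v$ in its cluster. It provides a fallback route to $v$ with extra cost $t'(v)$. The *near pivot*, at distance $t(v)$, is cheaper, but its cluster may miss some neighbors.

Of any two neighbors, one, say $u$, lies in the cluster of the near pivot of the other. Moreover, $t(v)+t'(u)\le2k-1$. If the message could use the near pivot of $v$, and the reply the far pivot of $u$, the total would be about $2k$. Letting a cheap direction pay for an expensive one is the idea behind the undirected scheme of Kadria and Roditty [KR25].

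**The difficulty.** In a directed graph, the path from $u$ to $v$ can leave a cluster that contains both of its ends [KR25, CL26]. The source lies in few clusters, so it has room for directions to the root of each. But a vertex in the middle of the path may be needed for about $m^2$ roots, and the path may have too many edges to be written in the header.

A simple remedy is to cross from $u$ to $v$ in the tree of another pivot. The cheap direction then pays for two trees, and balancing this against the fallback route gives Theorem 2.

**Routing to a color.** For Theorem 1, the crossing must cost $o(k)$. The crossing need not end at $v$. Any vertex that has the same near pivot, and about the same distance to it, is equally good. We give such vertices the same *color*. By the choice of the near pivots, only $m^{j+2}$ relevant colors occur within distance $j$.

Let $\delta$ be small, and let $J=o(k)$. Where balls of radius $J$ have size below $m^{(1+\delta)J}$, we cover the closed walks by trees of radius $O(J)$ and load $m^{1+O(\delta)}$. A larger ball becomes a *hub*, and buys one path to each nearby color. These paths are far smaller than the ball. We can therefore set aside everything that they touch, and handle it in a later phase.

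It remains to bring a message into a hub without letting it drift far from its color. We group the closed walks into small *cells*, and let every vertex keep pointers only for its cells of highest rank. A message that loses its pointer switches to a cell of higher rank. The drift is bounded by the diameter of a cell times the number of switches. A pigeonhole argument over $\Theta(\log k)$ radii makes this product $O(k/\log k)$. The drift must be $O(\delta J)$, so we take $\delta\approx1/\sqrt{\log k}$ and $J\approx k/\sqrt{\log k}$.

## 4 Routing with stretch $\frac83k$

In this section, we present the preprocessing and the routing algorithm of both schemes, and prove Theorem 2.

### 4.1 Preprocessing

**Scales and leaders.** The *scales* are the integer powers of $1+\frac1{8k}$. We first arrange that every vertex takes part in few scales. As in earlier work on roundtrip spanners [PRS+18], we use the hierarchy of strongly connected components.

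Let $G_{\le R}$ be the subgraph formed by the edges of weight at most $R$. As $R$ grows, its strongly connected components merge. A singleton is led by its only vertex, and a merged component inherits the *leader* of a largest component in the merge. Let $z_R(x)$ be the leader of the component of $x$. Whenever $z_R(x)$ changes, the component of $x$ at least doubles, so there are at most $\log_2n$ changes.

For $z\in V$, let $X(z)$ be the largest component led by $z$. We call $T(z,X(z))$ a *leader tree*. Every vertex is in at most $1+\log_2n$ leader trees.

A vertex $x$ is *active* at scale $R$ if $z_R(x)\ne z_{R/(2n)}(x)$. A change of leader at weight $w$ makes $x$ active only for $w\le R<2nw$. Hence every vertex is active at $O(k\log^2n)$ scales.

**Clusters.** Fix a scale $R$, and let $U$ be its set of active vertices. We omit $R$ from the notation. The *hop graph* is the undirected graph on $U$ in which two vertices are adjacent if they lie on a common closed walk of length at most $R$ in $G[U]$. Let $D(\cdot,\cdot)$ be its unweighted distance, which may be infinite.

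Apply Lemma 2 to $U$, with $\mu=m$ and $q=k$. For every $x\in U$, we use the list of all the vertices of $U$, sorted by their hop distance from $x$. Let $h_i(x)=D(x,A_i)$, where $D(x,\emptyset)=\infty$. Then
$$\big|\{c\in A_i: D(x,c)<h_{i+j}(x)\}\big|\le\lambda m^j\qquad(x\in U,\ i\ge0,\ j\ge1).\tag{1}$$
The *cluster* of $c\in U$ is $C(c)=\{x\in U: D(x,c)<h_{r(c)+1}(x)\}$, and its *cluster tree* is $T_c=T(c,C(c))$. We write $d_c$ for $d_{C(c)}$. By (1), every vertex is in at most $k\lambda m$ clusters of this scale.

**Pivots.** We compare pairs lexicographically. For $v\in U$, define:

- the *near pivot* $p(v)$, a vertex $c\in U$ that maximizes $\big(r(c)-D(v,c),\ r(c)\big)$;
- the *far pivot* $p'(v)$, a vertex $c\in U$ that maximizes $\big(2r(c)-D(v,c),\ r(c)\big)$.

The first of these two maxima is the *key* $\kappa(v)$. Let $t(v)=D(v,p(v))$ and $t'(v)=D(v,p'(v))$. Since $c=v$ is a candidate, both are finite, and $t(v)\le r(p(v))\le k-1$.

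Ties in the first coordinate go to the higher rank. Thus, for $i=r(p(v))$, $i'=r(p'(v))$, and $j\ge1$,
$$h_{i+j}(v)\ge t(v)+j+1\qquad\text{and}\qquad h_{i'+1}(v)\ge t'(v)+3.\tag{2}$$

The next lemma shows that a vertex is well connected to its own pivots inside their clusters.

**Lemma 3.** *Let $c\in\{p(v),p'(v)\}$. Then $v\in C(c)$ and $d_c(v,c)+d_c(c,v)\le D(v,c)\,R$.*

*Proof.* Let $i=r(c)$ and $t=D(v,c)$. By (2), $h_{i+1}(v)\ge t+2$, so $v\in C(c)$. Let $v=x_0,\ldots,x_t=c$ be a shortest path in the hop graph. For $0\le j<t$, take a closed walk of length at most $R$ in $G[U]$ through $x_j$ and $x_{j+1}$.

Every vertex $x$ of this walk has $D(x,v)\le j+1$ and $D(x,c)\le t-j$. Hence $h_{i+1}(x)\ge t-j+1>D(x,c)$, and $x\in C(c)$. Splicing the $t$ walks gives a closed walk through $v$ and $c$ in $G[C(c)]$, of length at most $tR$. ∎

**Labels and tables.** The scheme uses the leader trees, the cluster trees of all scales, and an *auxiliary family* of in-forests and out-trees. It also has a bound $b=O(k)$ on the number of legs. For Theorem 2, the auxiliary family is empty and $b=3$.

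The label $\mathtt L(v)$ lists the leader trees that contain $v$, and the trees $T_{p(v)}$ and $T_{p'(v)}$ of every scale at which $v$ is active. For each listed tree $T(c,X)$, it holds the identifier of the tree, the label of $v$ in its out-tree, and $d_X(c,v)$.

The table $\mathtt{RT}(u)$ holds the forwarding information of Section 2.1. In addition, for every leader tree or cluster tree $T(c,X)$ with $u\in X$, it holds a shortest itinerary of at most $b$ legs from $u$ to $c$, if one exists, and its length. This itinerary may use any tree or forest of the scheme.

**Lemma 4.** *If the auxiliary family has load $\Lambda\le n^{O(1)}$, then every table has $\widetilde O(m+\Lambda)$ words, and every label has $\widetilde O(k)$ words.*

*Proof.* A vertex is in $O(\log n)$ leader trees, and in at most $k\lambda m$ clusters at each of its $O(k\log^2n)$ active scales. Each of them contributes $\widetilde O(k)$ words to the table. Each auxiliary tree or forest contributes $\widetilde O(1)$ words. A label has $O(k\log^2n)$ entries of $\widetilde O(1)$ words. ∎

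### 4.2 The routing framework

The source $u$ considers every tree $T(c,X)$ in $\mathtt L(v)$ for which it stores an itinerary. It chooses one that minimizes the length of the itinerary plus $d_X(c,v)$. The message follows the itinerary to $c$, and then a down-leg to $v$.

The leader tree that spans $V$ is always available, so the message is delivered. The header has $\widetilde O(k)$ words. To bound $\hat d(u,v)$, it suffices to exhibit one tree $T(c,X)$ in $\mathtt L(v)$ with $u\in X$, and one itinerary of at most $b$ legs from $u$ to $c$.

### 4.3 Stretch analysis

We first compare the pivots of neighbors.

**Lemma 5.** *Let $x,y\in U$ with $D(x,y)\le1$. Then:*

1. *$x\in C(p'(y))$.*
2. *If $\kappa(x)\le\kappa(y)$, then $x\in C(p(y))$.*
3. *$t'(x)+t(y)\le2k-1$.*

*Proof.* Let $i'=r(p'(y))$. By (2), $h_{i'+1}(x)\ge t'(y)+2>D(x,p'(y))$. This proves Item 1.

Let $i=r(p(y))$. A vertex of $A_{i+1}$ within hop distance $t(y)+1$ of $x$ would give $\kappa(x)\ge(i-t(y),\,i+1)>\kappa(y)$. So if $\kappa(x)\le\kappa(y)$, then $h_{i+1}(x)>t(y)+1\ge D(x,p(y))$. This proves Item 2.

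Finally, $p(y)$ is a candidate for $p'(x)$, and $i\ge t(y)$. Hence
$$2(k-1)-t'(x)\ \ge\ 2r(p'(x))-t'(x)\ \ge\ 2i-(t(y)+1)\ \ge\ t(y)-1,$$
which is Item 3. ∎

Fix $u\ne v$, and let $R$ be the smallest scale with $R\ge\rho(u,v)$. Thus $R\le(1+\frac1{8k})\rho(u,v)$. Fix a shortest path in each direction. The pair is *easy* if one of the two paths contains a vertex that is not active at scale $R$.

**Lemma 6.** *If the pair is easy, then $\hat d(u,v)+\hat d(v,u)\le4R$.*

*Proof.* Let $x$ be such a vertex, and let $z=z_R(x)=z_{R/(2n)}(x)$. The component of $x$ in $G_{\le R/(2n)}$ contains a closed walk through $x$ and $z$ with at most $2n$ edges, and hence of length at most $R$. The two shortest paths form a closed walk through $x$ in $G_{\le R}$. Both walks lie in $X(z)$.

So in $G[X(z)]$, each of $u$ and $v$ is at roundtrip distance at most $2R$ from $z$. The two routes through the leader tree of $z$ have total length at most $4R$. ∎

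If the pair is not easy, any two vertices of the two paths are at hop distance at most $1$. The far pivots then give the *fallback routes*.

**Lemma 7.** *If the pair is not easy, then $\hat d(u,v)\le d(u,v)+t'(v)R$ and $\hat d(v,u)\le d(v,u)+t'(u)R$.*

*Proof.* Let $c=p'(v)$. By Lemma 5(1), the shortest path from $u$ to $v$ lies in $C(c)$. By Lemma 3,
$$d_c(u,c)+d_c(c,v)\le d(u,v)+d_c(v,c)+d_c(c,v)\le d(u,v)+t'(v)R.$$
The other direction is symmetric. ∎

*Proof of Theorem 2.* Lemma 4 bounds the sizes. We show that $\hat d(u,v)+\hat d(v,u)\le\frac{8k-1}3R$. This suffices, since $(8k-1)(1+\frac1{8k})<8k$. For an easy pair, the bound follows from Lemma 6.

Otherwise, assume by symmetry that $\kappa(u)\le\kappa(v)$. By Lemma 5(2), $u\in C(p(v))$. Let $x$ be a vertex of largest key on the shortest path from $u$ to $v$. (The covers of [RTZ08, CL26] are also analyzed through an extremal vertex of the path.) By Lemma 5(2), the whole path lies in $C(p(x))$.

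Consider the itinerary that goes from $u$ up to $p(x)$ and down to $v$ in $T_{p(x)}$, and then up to $p(v)$ in $T_{p(v)}$. Adding the final down-leg and applying Lemma 3 twice, we get
$$\hat d(u,v)\le d(u,v)+\big(t(x)+t(v)\big)R.$$

Let $\tau=\max\{t(x),t(v)\}$ and $f=2k-1-\tau$. By Lemma 5(3), $t'(u)\le f$ and $t'(v)\le f$. Together with Lemma 7, this gives
$$\hat d(u,v)+\hat d(v,u)\le\rho(u,v)+\big(f+\min\{2\tau,f\}\big)R.$$
Since $\min\{2\tau,f\}\le\frac23\cdot2\tau+\frac13f$, the right side is at most $R+\frac43(f+\tau)R=\frac{8k-1}3R$. ∎

## 5 Routing with stretch $2k+o(k)$

In this section, we prove Theorem 1. We keep the scheme of Section 4, and add an auxiliary family that replaces the detour through $p(x)$ by a much shorter one. For $k<64$, Theorem 1 follows from Theorem 2. So assume that $k\ge64$, and let
$$L=\lfloor\log_{64}k\rfloor\ge1.$$

### 5.1 Requests and colors

Fix a scale $R$. For every ordered pair $(u,v)$ of neighbors in the hop graph, choose a closed walk of length at most $R$ in $G[U]$ through $u$ and $v$. We call it the *request* of $(u,v)$, and call $v$ its *destination*. Requests of different pairs are regarded as different, even if their walks coincide.

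The *color* of a request with destination $v$ is
$$\Big(p(v),\ \big\lfloor d_{p(v)}(v,p(v))/R\big\rfloor\Big).$$
By Lemma 3, the second coordinate is in $\{0,\ldots,k-1\}$.

We split the requests into at most $k^2$ *groups* according to the pair $(r(p(v)),t(v))$. Fix a group $\mathcal W$, and note that $|\mathcal W|\le n^2$. Its *intersection graph* $I$ has node set $\mathcal W$, and two requests are adjacent if they share a vertex. Let $B(W,j)$ be the ball of radius $j$ around $W$ in $I$.

**Lemma 8.** *For every $W\in\mathcal W$ and every integer $j\ge0$, at most $m^{j+2}$ colors occur in $B(W,j)$.*

*Proof.* Let $(i,t)$ be the pair that defines the group. Let $v$ be the destination of $W$, and let $v'$ be the destination of a request in $B(W,j)$. Then $D(v,v')\le j+1$, so (2) gives
$$D(v,p(v'))\le t+j+1<h_{i+j+1}(v).$$
Since $p(v')\in A_i$, inequality (1) leaves at most $\lambda m^{j+1}$ possibilities for $p(v')$. There are thus at most $k\lambda m^{j+1}\le m^{j+2}$ colors. ∎

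A family of in-forests and out-trees *serves* a request $W$ if the following holds. For every vertex $u$ of $W$, there is a request $W'$ of the same color as $W$, such that every vertex of $W'$ can be reached from $u$ by an itinerary with $O(k)$ legs and length $O(kR/\sqrt L)$.

**Lemma 9.** *There is a family in $G[U]$ of load $\widetilde O(m^{1+4/\sqrt L})$ that serves every request of $\mathcal W$.*

We prove this lemma in Section 6.

### 5.2 Stretch analysis

*Proof of Theorem 1.* Let the auxiliary family be the union of the families of Lemma 9, over all scales and groups. Let $b=O(k)$ exceed the number of legs in their itineraries. A vertex is active at $O(k\log^2n)$ scales, each with at most $k^2$ groups. By Lemma 4, every table has $\widetilde O(n^{(1+4/\sqrt L)/k})$ words.

Fix $u$, $v$, and $R$ as in Section 4.3. By Lemma 6, we may assume that the pair is not easy. By symmetry, we may assume that $\kappa(u)\le\kappa(v)$. Let $c=p(v)$. By Lemma 5(2), $u\in C(c)$.

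The request of $(u,v)$ is served. So an itinerary of length $O(kR/\sqrt L)$ leads from $u$ to the destination $v'$ of a request of the same color. Thus $p(v')=c$ and $d_c(v',c)\le d_c(v,c)+R$. Append an up-leg from $v'$ to $c$ in $T_c$. By Lemma 3,
$$\hat d(u,v)\le O(kR/\sqrt L)+R+d_c(v,c)+d_c(c,v)\le\big(t(v)+O(k/\sqrt L)\big)R.$$
By Lemmas 7 and 5(3),
$$\hat d(v,u)\le R+t'(u)R\le\big(2k-t(v)\big)R.$$
Hence the roundtrip stretch is $2k+O(k/\sqrt L)$.

Finally, run this construction with $k'=\lceil(1+4/\sqrt L)k\rceil$ in place of $k$. Its parameter $L'$ is at least $L$, so $(1+4/\sqrt{L'})/k'\le1/k$. The tables have $\widetilde O(n^{1/k})$ words, and the roundtrip stretch is $2k'+O(k'/\sqrt{L'})=2k+O(k/\sqrt{\log k})$. ∎

## 6 Routing to a color

In this section, we prove Lemma 9. We first cover the requests by cells (Section 6.1), then show how a message moves between cells (Section 6.2), and finally build the hubs (Section 6.3). Let
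$$\beta=\lceil42k/L\rceil,\qquad g=\lceil\sqrt L\,\rceil,\qquad J=(g+1)\beta.$$
Since $L\le\sqrt k$, we have $\beta\ge42$ and $g\le\beta$. Also, $J=O(k/\sqrt L)$.

For a set $Q$ of requests, let $V(Q)$ be the set of their vertices. Two requests, or sets of requests, *meet* if they have a common vertex. We often use the following fact. If $Q$ is the node set of a path with $j$ edges in $I$, then any vertex of $V(Q)$ can reach any other in $G[V(Q)]$ by a walk of length at most $(j+1)R$.

### 6.1 Cells

A *cell of radius $s$* is a set $Q$ of requests with a *center* in $Q$, such that every request of $Q$ is within distance $s$ of the center in the induced graph $I[Q]$. A vertex *lies in* $Q$ if it belongs to $V(Q)$.

We construct cells by the random-shift clustering of Miller, Peng, and Xu [MPX13]. Filtser [Fil20] used this clustering to obtain sparse partitions, and the capped integer shifts appear in [FGdV21]. Appendix A proves the form that we need.

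**Lemma 10.** *Let $S\subseteq\mathcal X\subseteq\mathcal W$, let $\mu\ge1$, and let $\sigma$ and $q=O(k)$ be positive integers. Suppose that every ball of radius $\sigma+q$ in $I[\mathcal X]$ contains at most $\mu^q$ members of $S$. Then $\mathcal X$ contains pairwise disjoint cells of radius $\sigma+q$ such that:*

1. *Every request within distance $\sigma$ of $S$ in $I[\mathcal X]$ belongs to a cell.*
2. *Every vertex lies in at most $q\lambda\mu$ cells.*
3. *Every request of $\mathcal X$ meets at most $q\lambda\mu^2$ cells.*

Here the cells are disjoint as sets of requests, and may share vertices.

A *system* is a collection of pairwise disjoint cells for which there are positive integers $s$ and $a$, with $7sa\le\beta$, such that every cell has radius $3s$ and every request of $\mathcal W$ meets at most $m^a$ cells. Every subcollection of a system is a system.

**Lemma 11.** *There are $O(L\log n)$ systems such that every request of $\mathcal W$ belongs to a cell of one of them.*

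*Proof.* Let $W\in\mathcal W$. Since $|B(W,1)|\ge1$ and $|B(W,8^L)|\le n^2$, we can choose $s\in\{1,8,\ldots,8^{L-1}\}$ with
$$|B(W,8s)|\le n^{2/L}\,|B(W,s)|.$$
Classify the requests by $s$ and by $\lfloor\log_2|B(W,s)|\rfloor$. There are $O(L\log n)$ classes, and we cover each of them by one system.

Fix a class, and let $S$ be a maximal subset of it with pairwise distances greater than $2s$ in $I$. Every request of the class is within distance $2s$ of $S$.

Consider a ball of radius $3s$ that contains some $W_0\in S$. For the members $W$ of $S$ in this ball, the balls $B(W,s)$ are disjoint and are contained in $B(W_0,8s)$. Each has at least $|B(W_0,s)|/2$ elements. So the ball contains at most $2n^{2/L}$ members of $S$.

Apply Lemma 10 with $\mathcal X=\mathcal W$, $\sigma=2s$, $q=s$, and $\mu=(2n^{2/L})^{1/s}$. The cells have radius $3s$ and cover the class. Since $s\le\sqrt k\le k/4$ and $n\le m^k$, the number of cells that a request meets is at most
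$$s\lambda\mu^2\le4s\lambda\,n^{4/(Ls)}\le m^{1+4k/(Ls)}.$$
Let $a=\lceil1+4k/(Ls)\rceil$. Since $s\le\sqrt k\le k/L$, we get $7sa\le14s+28k/L\le\beta$. ∎

### 6.2 Switching between cells

A vertex may lie in $m^a$ cells, so it cannot store a pointer for each. The next lemma shows that $\lambda m$ pointers suffice if the message may end in a nearby cell.

**Lemma 12.** *Let $\mathcal Y$ be a system with parameters $s$ and $a$, and let every $Q\in\mathcal Y$ have a target $y(Q)\in V(Q)$. There is a family of in-forests of load at most $\lambda m$ with the following property. For every $Q_0\in\mathcal Y$ and $u\in V(Q_0)$, there is a sequence $Q_0,\ldots,Q_e$ of at most $a$ cells of $\mathcal Y$, in which consecutive cells meet, and an itinerary from $u$ to $y(Q_e)$ with at most $a$ legs and length at most $\beta R$.*

*Proof.* For every vertex, list the cells in which it lies, in any order. Each list has at most $m^a$ cells. Apply Lemma 2 to $\mathcal Y$, with $\mu=m$ and $q=a$. A vertex *keeps* the cells of highest rank in its list. By the lemma with $j=1$, it keeps at most $\lambda m$ cells.

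For $Q\in\mathcal Y$, take a shortest-path in-tree to $y(Q)$ in $G[V(Q)]$. Any two requests of $Q$ are within distance $6s$ in $I[Q]$, so this tree has depth at most $(6s+1)R\le7sR$. Let $F_Q$ consist of the edges of the tree whose tails keep $Q$. These in-forests have load at most $\lambda m$.

Start with an up-leg in $F_{Q_0}$. Suppose that the up-leg in $F_{Q_i}$ ends at $x$. If $x=y(Q_i)$, we stop. Otherwise, $x$ lies in $Q_i$ but does not keep it. So $x$ keeps a cell $Q_{i+1}$ of higher rank, and we continue in $F_{Q_{i+1}}$. There are only $a$ ranks, so we stop after at most $a$ legs, of total length at most $7saR\le\beta R$. ∎

### 6.3 Hubs

We now serve half of a system. Large balls pay for paths to the colors around them, in the spirit of path buying for additive spanners [BKMP10].

**Lemma 13.** *For every system $\mathcal Q$, there is a family of load $\widetilde O(m^{1+4/g})$ that serves all the requests of at least half of the cells of $\mathcal Q$.*

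*Proof.* Let $s$ and $a$ be the parameters of $\mathcal Q$. At any time, a cell is *free*, *attached*, or *deferred*. Initially, all cells are free. The *free graph* is the subgraph of $I$ induced by the requests of the free cells. The *open graph* is the subgraph induced by the requests of the free and attached cells. Both graphs only shrink.

**The construction.** As long as the free graph has a ball $K$ of radius $J$ that contains at least $m^{J+3\beta}$ centers of cells, we perform the following steps. We call the request $H$ at the center of this ball a *hub*, and call $K$ its *core*.

1. For every color that occurs within distance $J+\beta$ of $H$ in the open graph, choose a path with at most $J+\beta$ edges in the open graph from $H$ to a request of this color. Let $P$ be the set of requests on these paths.
2. Add to the family a double tree on $V(K\cup P)$, rooted at a vertex of $H$.
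3. Every free cell $Q$ that meets $K$ becomes attached to $H$. Its target $y(Q)$ is a vertex of $V(Q)\cap V(K)$.
4. Every cell that meets $P$ becomes deferred.

In the double tree of Step 2, every vertex is at distance at most $(J+\beta+1)R$ from the root, in each direction.

A later core consists of requests whose cells are still free after Step 3, so it does not meet $K$. Likewise, by Step 4, the paths of a later hub do not meet $P$. Hence every vertex is in at most two of these double trees.

**The deferred cells.** In each iteration, at least $m^{J+3\beta}$ cells stop being free. So there are at most $|\mathcal Q|/m^{J+3\beta}$ iterations.

Distances in the open graph are at least those in $I$, so by Lemma 8, Step 1 chooses at most $m^{J+\beta+2}$ paths. Each path has at most $J+\beta+1\le2\beta^2\le m^\beta/2$ requests, and each request meets at most $m^a$ cells. Since $a+2\le\beta$, the number of cells deferred in one iteration is at most
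$$m^{J+\beta+2}\cdot\tfrac12m^\beta\cdot m^a\le\tfrac12m^{J+3\beta}.$$
Thus at most half of the cells are ever deferred. We serve all the others.

**The attached cells.** Let $\mathcal Y$ be the set of cells whose final state is attached. Add the in-forests of Lemma 12 for $\mathcal Y$.

Let $W\in Q_0\in\mathcal Y$, and let $u$ be a vertex of $W$. The lemma gives cells $Q_0,\ldots,Q_e\in\mathcal Y$ and an itinerary from $u$ to $y(Q_e)$. Let $H$ be the hub to which $Q_e$ is attached, and let $K$ and $P$ be its two sets.

None of $Q_0,\ldots,Q_e$ is ever deferred. So when Step 1 was performed for $H$, the open graph contained all these cells, as well as $K$. In this graph, crossing one of the cells takes at most $6s$ edges. Passing to the next cell, or from $Q_e$ to $K$, takes at most one more edge. Therefore the distance from $W$ to $H$ in the open graph was at most
$$a(6s+1)+J\le\beta+J.$$

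It follows that $P$ contains a request $W'$ of the color of $W$. Since $y(Q_e)\in V(K)$, the message can continue up to the root of the double tree of $H$, and then down to any vertex of $W'$. The whole itinerary has at most $a+2=O(k)$ legs, and length at most $\beta R+2(J+\beta+1)R=O(kR/\sqrt L)$. So $W$ is served.

**The free cells.** Let $\mathcal X$ be the union of the cells whose final state is free, and let $S$ be the set of their centers. In $I[\mathcal X]$, every request is within distance $3s\le\beta$ of $S$. Since the construction has stopped, every ball of radius $J$ in $I[\mathcal X]$ contains fewer than $m^{J+3\beta}=m^{(g+4)\beta}$ members of $S$.

Apply Lemma 10 with $\sigma=\beta$, $q=g\beta$, and $\mu=m^{1+4/g}$. We get new cells of radius $J$ that cover $\mathcal X$. For each new cell $Q$, add a double tree on $V(Q)$, rooted at a vertex of its center. These trees have load $O(q\lambda\mu)=\widetilde O(m^{1+4/g})$. They serve every $W\in\mathcal X$ with $W'=W$, using two legs of total length at most $2(J+1)R$. ∎

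*Proof of Lemma 9.* Take the systems of Lemma 11. Apply Lemma 13 to each system, then to its remaining cells, and so on. A system has at most $n^2$ cells, so $O(\log n)$ applications serve all of its requests. The union of the resulting $O(L\log^2n)$ families lies in $G[U]$ and serves every request of $\mathcal W$. Since $g\ge\sqrt L$, its load is $\widetilde O(m^{1+4/\sqrt L})$. ∎

## 7 Discussion

Under the girth conjecture, Theorem 1 determines the best roundtrip stretch for tables of $\widetilde O(n^{1/k})$ words up to a factor of $1+o(1)$, as $k$ grows. It does not determine the exact value. In particular, for $k=3$, the bounds remain $5$ and $7$.

**Problem 1.** Can the term $O(k/\sqrt{\log k})$ be removed, or do directed graphs require roundtrip stretch above $2k-1$?

Our bounds concern the sum of the two routes, and one direction alone may still cost about $2k\rho(u,v)$.

**Problem 2.** Can the same storage guarantee $\hat d(u,v)\le(1+o(1))\,k\,\rho(u,v)$ for every ordered pair?

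## A Proofs of the sampling bounds

*Proof of Lemma 2.* For $1\le i<q$, put each element of $A_{i-1}$ in $A_i$ independently with probability $1/\mu$. Fix a list and $i<q$.

Suppose that $i+j<q$, and condition on $A_i$. Each of its elements is in $A_{i+j}$ independently with probability $\mu^{-j}$. So the bound fails with probability at most $(1-\mu^{-j})^{\lambda\mu^j}\le e^{-\lambda}$.

For $i+j\ge q$, it suffices to consider $j=q-i$. The number of elements of $A_i$ in the list is binomial, with mean at most $\mu^{q-i}=\mu^j$. By the Chernoff bound, it exceeds $\lambda\mu^j$ with probability at most $(e/\lambda)^{\lambda\mu^j}\le e^{-\lambda}$, for $\lambda\ge8$.

There are at most $n^3q^2$ bad events. For a suitable $\lambda=O(\log n)$, none of them occurs with probability at least $1/2$. ∎

*Proof of Lemma 10.* Let $\operatorname{dist}$ denote distance in $I[\mathcal X]$. We consider two kinds of nonempty sets $Z\subseteq\mathcal X$:

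- the requests through a given vertex, for which we set $j=1$;
- a given request together with its neighbors, for which we set $j=2$.

In both cases, $Z$ has diameter at most $j$, and is contained in a ball of radius $1$. For each $Z$, list the members of $S$ within distance $\sigma+q-1$ of $Z$, in order of their distance from $Z$. By assumption, the list has length at most $\mu^q$. Apply Lemma 2 to $S$ and these at most $n+n^2$ lists.

Each $W\in\mathcal X$ *picks* the $c\in S$ that maximizes $(r(c)-\operatorname{dist}(W,c),\ r(c))$, breaking the remaining ties by a fixed order on $S$. It joins the cell of $c$ if $r(c)-\operatorname{dist}(W,c)\ge-\sigma$. Every request within distance $\sigma$ of $S$ joins a cell, which proves Item 1.

Suppose that $W$ joins the cell of $c$. Then $\operatorname{dist}(W,c)\le\sigma+q-1$. If $W\neq c$, let $W_1$ be the next request on a shortest path from $W$ to $c$. Moving from $W$ to $W_1$ raises the first coordinate by exactly $1$ for $c$, and by at most $1$ for every other member of $S$. So $W_1$ also picks $c$ and joins its cell. By induction, the whole path is in the cell. Thus every nonempty cell has radius $\sigma+q$, with center $c$.

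Finally, suppose that some $W\in Z$ is in the cell of $c$, and let $i=r(c)$. Then $c$ is in the list of $Z$. If some $c'\in A_{i+j}$ preceded $c$ in this list, we would have
$$\operatorname{dist}(W,c')\le\operatorname{dist}(Z,c')+j\le\operatorname{dist}(W,c)+j,$$
and $W$ would prefer $c'$ to $c$. So no element of $A_{i+j}$ precedes $c$, and $c\notin A_{i+j}$. By Lemma 2, there are at most $\lambda\mu^j$ such centers $c$ of each of the $q$ ranks. This proves Items 2 and 3. ∎
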